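\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,cite,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Scale-separated flux vacua with\\[0.3cm] fully localised O6 planes}

\vspace{1.2cm}
{\bf Abstract}
\end{center}

{\small We prove that massive IIA supergravity has exact supersymmetric AdS$_4$ solutions of DGKT type in which the O6 planes are neither smeared nor thickened. The internal space is a freely acting $\mathbb Z_2\times\mathbb Z_2$ quotient of a six-torus, with four families of non-parallel, non-intersecting O6 planes. The AdS radius is arbitrarily large compared with its size. The source-free equations hold all the way to the singular surfaces where $e^{-4A}$ vanishes, and in suitable variables the solution continues analytically into the O6 holes behind them. Each singularity is that of an O6 plane in flat space, up to a regular $O(6,6)$ rotation which tends to the identity at large $F_4$ flux. Away from the planes the solution approaches the smeared one, with an error inversely proportional to the flux.}

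\newpage

\section{Introduction}

The DGKT vacua of massive IIA supergravity \cite{DGKT,CFI} have weak coupling, large volume and an AdS radius much larger than the internal space, all controlled by an unbounded $F_4$ flux $n$. They solve the 10D equations when the O6 planes are smeared \cite{Acharya}. Whether they survive localisation has been doubted for a long time \cite{Banks,McOrist}, and the answer bears on the conjectured absence of scale separation \cite{LPV}.

Two kinds of results are available. For parallel planes the backreaction reduces to one Poisson equation \cite{Blaback}. Baines and Van Riet \cite{BVR} used this to work out a localised solution with Romans mass on $\mathbb T^3/\mathbb Z_2$, and showed that it approaches the smeared one at weak coupling. That vacuum is 7D Minkowski space, breaks supersymmetry and has flat directions. They asked whether a scale-separated 4D $N=1$ vacuum likewise comes from a true 10D solution with acceptable singularities.

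For DGKT itself the results are perturbative in $1/n$. The first order was found in \cite{Junghans,MPQT}, constraints on the second order in \cite{Emelin}, and the second-order fields on $\mathbb T^6/\mathbb Z_2^2$, including intersections, in \cite{Aikot}. Such expansions do not prove that a solution exists. They also cannot reach the O6 singularity, where all orders are equally large. Nonlinear solutions near a single plane were studied numerically in \cite{ST}, but they lie on a branch that does not describe DGKT \cite{MPQT}. Intersections, on the other hand, are not essential. They are absent on a smooth Calabi--Yau \cite{JunghansNote}, and smeared vacua on a smooth flat Calabi--Yau were recently given in \cite{Smooth}.

In this paper we answer the question of \cite{BVR} for a vacuum of this last kind. Let $r$ be the flat distance to the nearest O6 plane, in units of the torus size. An O6 plane in flat space has $e^{-4A}=1-\eps/r$. Spacetime ends at $r=\eps$, and the region behind this surface is called the hole. For us $\eps\sim1/n$, and we prove the following.

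\medskip
\noindent\emph{Fix $0<\eta<1$. For all large enough $n$, the $N=1$ supersymmetry conditions and the source-free Bianchi identities, in the form given in section~\ref{sec:bps}, have an exact real analytic solution on the whole region $r>\eta\eps$. Its warp factor obeys
\be\label{main}
e^{-4A}=\prod_{I=0}^3\big(1+4\pi\eps\,G_I\big)+O\big(\eps^2r^{-3/2}\big)
\ee
uniformly, where $G_I$ are the Green's functions of the four families of planes. It has a simple zero on a hypersurface $r=\eps(1+O(\eps^{1/2}))$ around each plane. Outside these hypersurfaces the fields are regular and solve all 10D equations of motion. Near them the pure spinors are those of the flat-space O6 plane, up to a normalisation and an $O(6,6)$ rotation which are both analytic and equal to $1+O(\eps^{1/2})$.}
\medskip

So all charge sits inside the holes, as in \cite{BVR}. But the vacuum is now supersymmetric, four-dimensional and scale separated, and the equations are truly nonlinear.

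The proof has two steps. We first solve the equations with an auxiliary source confined to thin tubes, in a norm that makes the solution strongly analytic along the tubes. We then discard the tubes and continue the exterior solution inwards with the Cauchy--Kovalevskaya theorem. This works because the radial evolution stays regular where $e^{-4A}=0$. Continuation into an O6 hole was noticed for explicit AdS$_7$ solutions in \cite{CDT}, and the same theorem has been used to build folded hyperk\"ahler metrics \cite{Biquard}.

\section{The smeared AdS$_4$ vacuum}\label{sec:smeared}

On $\mathbb T^6=\mathbb R^6/\mathbb Z^6$ we take $\omega=\sum_i\d x^i\wedge\d y^i$, $\vol=\omega^3/6$ and $\Omega=i\prod_i(\d x^i+i\d y^i)$. We write $h_0=\mathrm{Re}\,\Omega=\sum_I\nu_I$. The forms $\nu_I$ and the three-tori $\Sigma_I$ to which they are normal are
\be
\begin{aligned}
\nu_0&=\d y^1\d y^2\d y^3\,, &\quad \Sigma_0&:\ y^1=y^2=y^3=0\,,\\
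\nu_1&=-\d y^1\d x^2\d x^3\,, & \Sigma_1&:\ y^1=\tfrac12,\ x^2=0,\ x^3=\tfrac12\,,
\end{aligned}
\ee
with $I=2,3$ obtained by cyclic permutation. Each coordinate is normal to exactly two of the $\Sigma_I$, one sitting at $0$ and one at $\frac12$. Hence the $\Sigma_I$ are disjoint and $\nu_I\wedge\nu_J=0$.

The orientifold group is generated by the reflections of $\mathbb R^6$ in all lifts of the $\Sigma_I$. If a word contains an odd number of reflections from each of two families, it shifts their common normal coordinate by an odd integer. Any other word is a translation, or a generator times a translation along its plane. So apart from the identity only the generators have fixed points. The even words therefore act freely, and the quotient by them is a smooth flat Calabi--Yau $X$ with holonomy $\mathbb Z_2\times\mathbb Z_2$, of the type classified in \cite{Oguiso}. The O6 locus $\Pi\subset X$ is the image of the planes.

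We work on $\mathbb T^6$ and impose the finite symmetry group $\mathcal G$ generated by the four reflections, the inversion $(x,y)\to-(x,y)$ and the cyclic permutation. Symmetric solutions on $\mathbb T^6$ lift to $\mathbb R^6$ and descend to the orientifold of $X$.

The string-frame metric is $e^{2A}\d s^2_{\mathrm{AdS}_4}+\d s_6^2$, with AdS radius $1/\mu$. The scaling symmetries of supergravity let us set the torus size and the coupling to one. The smeared solution \cite{Acharya} then has a flat metric, $A=\phi=0$ and
\be
H=2\mu h_0\,,\qquad F_0=5\mu\,,\qquad F_4=\tfrac32\mu\,\omega^2\,,\qquad F_2=F_6=0\,.
\ee
The tadpole of $\d F_2=F_0H-4\pi\eps\sum_I\delta_I\nu_I$ relates the two parameters:
\be
4\pi\eps=10\mu^2\,.
\ee

To restore string units, $2\pi\sqrt{\alpha'}=1$, we multiply the metric and $H$ by $L^2$, $e^\phi$ by $g_s$ and $F_p$ by $L^{p-1}/g_s$. A Romans mass $M$ and an O6 charge $-4$ on the covering space require $5\mu=Mg_sL$ and $\pi\eps L=g_s$. The period $n$ of $F_4$ on a coordinate $\mathbb T^4$ is $3\mu L^3/g_s$. Hence
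\be\label{scaling}
g_sL^3=\frac{10}{M^2}\,,\qquad n=\frac35ML^4=\frac{6}{\pi M\eps}\,,\qquad \frac{L_{\rm AdS}}{L}=\sqrt{\frac{5Mn}{12}}\,.
\ee
For $M=2$ the class $[H]=2[\Pi]$ is integral and even. The limit $\eps\to0$ is the DGKT limit.

\section{BPS equations that extend into the O6 hole}\label{sec:bps}

Supersymmetry is equivalent to the pure spinor equations \cite{GMPT,Tomasiello}
\be\label{pure}
\d_H\Phi_+=-2\mu e^{-A}\mathrm{Re}\,\Phi_-\,,\qquad F=\mathcal J_+\cdot\d_H\big(e^{-3A}\mathrm{Im}\,\Phi_-\big)+5\mu e^{-4A}\mathrm{Re}\,\Phi_+\,,
\ee
in the conventions of \cite{MPQT}. Here $\d_H=\d-H\wedge$, and $\Phi_\pm$ are compatible and have equal norm $e^{3A-\phi}$. Together with $\d H=0$ and $\d_HF=0$ they imply all equations of motion \cite{LT,KT}. As in \cite{MPQT}, the physical fluxes differ from $H$ and $F$ by a $B$-transform determined by $\Phi_\pm$.

We now rewrite the DGKT branch of (\ref{pure}) so that nothing is singular at $e^{-4A}=0$. The flux formulas are those of \cite{ST,MPQT} in other variables. Their massless limit is the system studied in \cite{TsengYau,FPPZ}, whose extension to degenerate three-forms appears in \cite{Fei}.

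Keep $\omega$ fixed and let $\Lambda$ be the contraction with it, $\Lambda\omega=3$. The unknowns are a positive function $\tau$ and a three-form $h$ which is closed and primitive, $\omega\wedge h=0$. Put
\be
J=\frac\omega\tau\,,\qquad \Phi_+=\tau e^{-iJ}\,,\qquad H=2\mu h\,,\qquad p=\frac{\d\tau}{2\mu}\,.
\ee
The first equation in (\ref{pure}) then says
\be\label{rho}
\rho\equiv e^{-A}\mathrm{Re}\,\Phi_-=-p+\tau h-\tfrac12p\wedge J^2\,.
\ee
The operator $\mathcal J_+=J\wedge{}-\tau\Lambda$ annihilates $\rho$, which is the compatibility condition.

The real part of a pure spinor determines its imaginary part through Hitchin's quartic invariant $q(\rho)$ \cite{Hitchin}. We divide it by $\vol^2$ and normalise it to $q(h_0)=1$. Write $\langle\rho,K\rangle=\rho_3\wedge K_3-\rho_1\wedge K_5-\rho_5\wedge K_1$. Equality of the norms fixes $S\equiv e^{-4A}$, $K\equiv e^{-3A}\mathrm{Im}\,\Phi_-$ and the dilaton:
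\be\label{SK}
S=\tau^2q(\rho)\,,\qquad \langle\delta\rho,K\rangle=\tau\,\delta q\,\vol\,,\qquad e^{-2\phi}\sqrt{g_6}=S^{3/2}/\tau\,.
\ee
Thus $S$ and $K$ are polynomials in $h$, $p$ and $\tau^{\pm1}$, and make sense for either sign of $S$. Where $S>0$ the pair $\Phi_\pm$ defines a non-degenerate generalised metric. Its signature is constant on each connected component of that region.

Compatibility, purity ($\Phi_{-,1}\wedge\Phi_{-,3}=0$) and homogeneity give
\be\label{alg}
\begin{gathered}
K_5=\tfrac12K_1\wedge J^2\,,\qquad\omega\wedge K_3=0\,,\qquad p\wedge K_3=-\tau h\wedge K_1\,,\\
\tau h\wedge K_3+p\wedge K_1\wedge J^2=4S\,\vol/\tau\,.
\end{gathered}
\ee
With $\cK=\tau K_3$ it follows that $(\d_HK)_4=\d\cK/\tau$ and $(\d_HK)_6=\frac12\d K_1\wedge J^2-8\mu S\,\vol/\tau^2$. The second equation in (\ref{pure}) becomes $F_6=0$ and
\be\label{fluxes}
F_0=\tau(5\mu S-\Lambda\d K_1)\,,\qquad F_2=-\Lambda\d\cK\,,\qquad F_4=J\wedge\d K_1+\big(\tfrac12F_0-\mu\tau S\big)J^2\,.
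\ee
Any primitive three-form $\alpha$ obeys $\d\alpha=\omega\wedge\Lambda\d\alpha$, so the operator $\cD=\d\Lambda\d$ maps it to a closed primitive three-form. The Bianchi identities for $F_0$ and $F_2$ are solved if
\be\label{BPS}
\Lambda\d K_1=5\mu\,(S-1/\tau)\,,\qquad \cD\cK=-4\pi\eps\,h\,,
\ee
where the first equation sets $F_0=5\mu$.

The $F_4$ identity then follows, as observed in \cite{ST}. We need a version that holds even if the second equation in (\ref{BPS}) fails. Consider $\mathcal I=\int4S\,\vol/\tau$ as a functional of $\omega,\tau,h$. Varying (\ref{rho}), using (\ref{SK}) and (\ref{alg}), and integrating $\delta p$ by parts, we find
\be
\delta\mathcal I=\int4\,\delta h\wedge\cK+\frac{4F_0}{\mu\tau^3}\,\delta\tau\,\vol+\delta\omega\wedge Y\,,\qquad Y=\frac{4}{\tau^2}\,p\wedge K_1\wedge\omega-\frac{2S}{\tau}\,\omega^2\,.
\ee
This vanishes for a diffeomorphism $\xi$. Since $\iota_\xi h\wedge\omega=-\iota_\xi\omega\wedge h$ and $\xi(\tau)\vol=-\frac12\iota_\xi\omega\wedge\d\tau\wedge\omega^2$, the coefficient of $\iota_\xi\omega$ gives $\frac\mu2\d Y=H\wedge F_2+F_0\tau^{-3}\d\tau\wedge\omega^2$. But $F_4=\d(K_1\wedge J)+\frac\mu2Y+\frac12F_0J^2$, and so
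\be\label{noether}
\d F_0=0\quad\Longrightarrow\quad\d F_4=H\wedge F_2\quad\Longrightarrow\quad h\wedge\d F_2=0\,.
\ee
Hence (\ref{BPS}) is all we have to solve.

The quartic is even in $p$ and in $h$ separately, because multiplying all one-forms by $i$ preserves it. So (\ref{BPS}) is invariant under $\omega\to-\omega$ and under $h\to-h$. We call a configuration symmetric if $\tau$ is $\mathcal G$-invariant and $h$ transforms like $h_0$. For the reflections this is the O6 projection.

As an example take $\tau=1$ and $h=\sum_IS_I\nu_I$. Then
\be\label{diag}
S=S_0S_1S_2S_3\,,\qquad\cK=\sum_I\frac{S}{S_I}\star\nu_I\,,
\ee
with the flat Hodge star. The O6 plane in flat space is the case $\mu=0$ and
\be\label{flat}
h=h_S\equiv h_0+(S-1)\nu_0\,,\qquad S=1-\frac\eps r\,,\qquad r=|y|\,.
\ee
It has the metric $g_S=S^{-1/2}\d x^2+S^{1/2}\d y^2$, with $e^\phi=S^{-3/4}$ and $F_2=-\star_3\d S$.

Finally we need the principal symbol of (\ref{BPS}) at $h_S$, for the covector $\d y^1$. Let $a,b$ be even forms on the $\mathbb R^4$ with coordinates $x^2,y^2,x^3,y^3$, and define $a\cdot b$ by $a_2\wedge b_2-a_0b_4-a_4b_0=2(a\cdot b)\vol_4$. Invariance under $SL(2)\times\mathrm{Spin}(4,4)$ gives
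\be\label{gram}
q(\d y^1\wedge a+\d x^1\wedge b)=(a\cdot a)(b\cdot b)-(a\cdot b)^2\,.
\ee
For $h_S$ we have $a=S\,\d y^2\d y^3-\d x^2\d x^3$ and $b=b_*\equiv-\d y^2\d x^3-\d x^2\d y^3$, so $a\cdot a=S$, $b_*\cdot b_*=1$ and $a\cdot b_*=0$.

The symbol of $\cD$ keeps only the term $\d x^1\wedge b$ of a primitive three-form and sends it to $-\d y^1\wedge b$. Its image consists of the forms $\d y^1\wedge\delta a$, with $\delta a$ a primitive two-form. These are exactly the polarisations of closed primitive three-forms. Differentiating (\ref{gram}), we find that the linearised operators have symbols
\be\label{symbol}
\cD\cK:\ \d y^1\wedge\delta a\mapsto\d y^1\wedge\big(\delta a-(\delta a\cdot b_*)b_*\big)\,,\qquad -\Lambda\d K_1:\ \delta p=\d y^1\mapsto1\,.
\ee
\emph{Neither depends on $S$.} This is what will carry us into the hole.

The zero mode $\delta a\propto b_*$ comes from Hamiltonian diffeomorphisms. To lift it, define $\lambda(u)$ by $u\wedge h_0=2\lambda(u)\vol$, so that $\lambda(\d y^1\wedge\delta a)=-\delta a\cdot b_*$. Let $\cK'$ and $K_1'$ be the derivatives with respect to $h$ and $p$ at the smeared solution. There $SU(3)$ makes all covectors equivalent. So for closed primitive $u$ and functions $t,\lambda$,
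\be\label{linear}
\cD\big(\cK'u+\lambda(u)h_0\big)=\Delta u\,,\qquad-\Lambda\d(K_1'\d t)=\Delta t\,,\qquad h_0\wedge\cD(\lambda h_0)=-2\Delta\lambda\,\vol\,,
\ee
where $\Delta=\sum\partial^2$ is the flat Laplacian.

\section{The localised solution}

\subsection{An auxiliary problem}

Let $r_0=R\eps$ with $R$ large but fixed, and call the regions $r\le r_0$ the tubes. Let $\zeta$ be a smooth radial function of unit integral supported in the unit ball. Let $\zeta_I=r_0^{-3}\zeta(r/r_0)$ around $\Sigma_I$, and put $j_0=4\pi\eps\sum_I\zeta_I\nu_I$. We write $\tau=1+c+2\mu t$, with $c$ constant and $\int t=0$, so that $p=\d t$. We also abbreviate
\be
N_3=\cK-\cK'(h-h_0)\,,\qquad N_1=K_1-K_1'p\,,\qquad U=S-1/\tau\,.
\ee
We first solve, on all of $\mathbb T^6$,
\be\label{aux}
\Delta h+\cD(N_3+\alpha)=j_0-4\pi\eps h\,,\qquad\Delta t=\Lambda\d N_1-5\mu U\,,\qquad h\wedge(j_0-\cD\alpha)=0\,.
\ee
The extra unknown $\alpha$ is a primitive three-form supported in the tubes, which transforms like $\cK$ under $\mathcal G$. It makes the source compatible with (\ref{noether}).

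Suppose (\ref{aux}) holds and $\sup|h-h_0|$ is small. The second equation says that $F_0=5\mu$. By (\ref{linear}) the first says, with $\lambda=\lambda(h)$,
\be\label{dF2}
\d F_2=F_0H-(j_0-\cD\alpha)+\cD(\lambda h_0)\,.
\ee
Wedging with $h$ and using (\ref{noether}) gives $2\Delta\lambda\,\vol=(h-h_0)\wedge\cD(\lambda h_0)$. On a torus $\|\Delta\lambda\|_{L^2}=\|\partial^2\lambda\|_{L^2}$, so $\lambda$ is constant. Hence a solution of (\ref{aux}) solves (\ref{BPS}) outside the tubes.

Let $\Delta^{-1}$ be the Green's operator on the non-zero modes. Our approximate solution is
\be\label{approx}
h_1=\sum_IS_I\nu_I\,,\qquad S_I=1+4\pi\eps\,\Delta^{-1}\zeta_I\,,\qquad t_1=-5\mu\,\Delta^{-1}\sum_I(S_I-1)\,,
\ee
with $c=\alpha=0$. It is the first-order solution of \cite{Junghans,MPQT} with a thickened source. Outside the tubes $\Delta^{-1}\zeta_I$ equals $G_I=\Delta^{-1}\delta_I$ up to a constant of order $r_0^2$.

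\subsection{Norms and estimates}

Near each plane we choose $SU(3)$ coordinates in which it is $y=0$. On $r<\frac14$ a form splits into blocks $(k,\ell)$. Here $k$ is the momentum along the plane and $\ell$ is the total spin under the $SO(3)$ that rotates $y$, $\d y$ and $\d x$. The orbital angular momentum of the components differs from $\ell$ by at most two. In the spirit of Agmon's estimates \cite{Agmon}, let $W$ multiply each block by $e^\Theta$, where
\be
\Theta=\chi_1(r)\,\sigma|k|+\chi_2(r)\max\big(Z(\ell-5)-\sigma|k|,\,0\big)\,,
\ee
and let $W=1$ elsewhere. The cutoffs take values in $[0,1]$. The first equals $1$ for $r\le\frac18$ and vanishes near $r=\frac14$. The second equals $1$ near $r=0$, vanishes for $r\ge\delta$, and varies so slowly in $\log r$ that $|(r\partial_r)^j\chi_2|\le\sigma/Z$ for $1\le j\le12$.

The constants are chosen in this order: $\sigma$ small, $R$ large, $Z$ large, $\delta$ small, and finally $\eps$ small. We write $C$ for constants independent of $R,Z,\delta,\eps$, and $C_Z$ for constants that are merely independent of $\eps$. It is essential that $R$ can be chosen before $Z$, because $Z$ measures how far inwards we can continue. For small $\eps$ both cutoffs equal $1$ on $r\le3r_0$.

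Let $V$ be a finite set of smooth vector fields which near each plane consists of $\partial_{x^i}$, $y^i\partial_{y^j}$ and $r_0\partial_{y^i}$, and which spans the tangent space elsewhere. For $m=0,2$ define
\be
|f|_m=\sum_{i\le m}\sum_{j\le8}\big\|V^j(r_0\partial)^if\big\|_{L^2}\,,\qquad\|f\|_m=|Wf|_m\,.
\ee
Near a plane, $|\cdot|_m$ is uniformly equivalent to a Hilbert norm in which the blocks are orthogonal. Commuting $V$ or $r_0\partial$ with $W$ shifts $\ell$ by a bounded amount, or trades a radial derivative for a tangential one. So up to factors $C_Z$ we may put $W$ outside the derivatives. The Sobolev inequality on dyadic shells, with only $y$ rescaled, gives
\be\label{point}
|f(x,y)|\le C_Z(r+r_0)^{-3/2}\|f\|_2\,.
\ee
We need three further estimates.

\paragraph{Linear operators.} Let $P$ be a homogeneous second-order operator with constant $SU(3)$-invariant coefficients. Then
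\be\label{E1}
\|P\Delta^{-1}f\|_2\le C\|f\|_2\,,\qquad r_0^2\|Pf\|_0\le C\|f\|_2\,.
\ee
Without $W$ this is standard: $\partial^2\Delta^{-1}$ and its repeated commutators with smooth vector fields are pseudodifferential operators of order zero. To include $W$ we show
\be\label{conj}
|(WPW^{-1}-P)f|_m\le C\big(\sigma+\delta Ze^{2Z}/\sigma\big)\sum_{j\le2}|\partial^jf|_m\,,
\ee
where $C$ is also independent of $\sigma$. There are two kinds of terms.

The first kind arises when $\partial_y$ hits $\Theta$. Each derivative that does so is replaced by a factor bounded by $C\sigma(1+|k|)$ or $C\sigma\ell/r$, except that two derivatives on the same $\Theta$ share one $\sigma$. The factor $\ell/r$ occurs only for $\ell>5$. Then the components of $f$ and $\partial f$ have non-zero orbital angular momentum, so on each sphere $\ell/r$ is bounded by an angular gradient. This remains true after acting with $r\partial_r$, rotations and $\partial_x$. These terms give $C\sigma$.

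The second kind arises because the terms of $P$ containing $\partial_x$ change $\ell$, by at most two. They acquire a factor $e^{\Theta(\ell')-\Theta(\ell)}-1$. It is at most $e^{2Z}$, and vanishes unless $r\le\delta$ and $\sigma|k|\le Z\ell$. There we can replace one $\partial_x$ by $Z\ell/\sigma$, and $\ell$ by $1+|y\times\partial_y|$. What is left is $r\,\partial^2f$ and $\partial f$ restricted to $r\le\delta$. Both gain a factor $\delta$, the second by Hardy's inequality in $\mathbb R^3$. This proves (\ref{conj}).

Now $W$ fixes constant forms and preserves averages. So for small $\sigma$ and $\delta$, a Neumann series inverts $W\Delta W^{-1}$ on the non-zero modes, and (\ref{E1}) follows. It also follows that $\Delta^{-1}$ and $\partial\Delta^{-1}$ have norm at most $C_Z$.

\paragraph{Products.} For $m=0,2$,
\be\label{E2}
\|fg\|_m\le C_Z\,\eps^{-3/2}\|f\|_2\|g\|_m\,.
\ee
To see this, write $\Theta=(\chi_1-\chi_2)\sigma|k|+\chi_2\max(Z(\ell-5),\sigma|k|)$, which is subadditive in $(k,\ell)$ up to a constant. Work on a surface $\mathbb T^3\times S^2$ of fixed $r$, with unit measure. A block of spin $\ell$ has supremum at most $C(1+\ell)^{1/2}$ times its $L^2$ norm, and it couples a given spin to at most $C(1+\ell)$ others. Hence
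\be\label{slice}
\|W(fg)\|_{L^2}\le C_Z\sum_{k,\ell}(1+\ell)^{3/2}\|Wf_{k\ell}\|_{L^2}\|Wg\|_{L^2}\le C_Z\|Wf\|_{H^4}\|Wg\|_{L^2}\,.
\ee
In each term of the Leibniz expansion one factor carries at most four $V$'s, and it can take the four extra tangential derivatives. For the radial integral we use H\"older's inequality. The embeddings $H^2(\mathbb R^3)\subset L^\infty$ and $H^1(\mathbb R^3)\subset L^4$ at scale $r_0$ cost $r_0^{-3/2}$ and $r_0^{-3/4}$. We apply the first to one factor or the second to both, depending on how the derivatives $r_0\partial$ are distributed. Away from the planes the ordinary Sobolev inequality suffices.

\paragraph{The background.} Near $\Sigma_I$, the function $S_I-1$ is a radial function, equal to $-\eps/r$ outside the tube, plus $\eps$ times an analytic function. The other $S_J-1$ are $\eps$ times analytic functions. Similarly $t_1$ and $\d t_1$ are $\mu\eps$ times the sum of a bounded radial part and an analytic part. The analytic functions are uniformly bounded on a fixed complex neighbourhood, so for small $r$ their blocks decay like $e^{-|k|/C}(Cr)^{\ell-2}$. This beats $e^\Theta$ once $\sigma$ and $\delta e^Z$ are small.

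The radial part of $S_I-1$, cut off with $\chi_1$, commutes with $W$. It is at most $C/R$, together with its derivatives along $V$ and $r_0\partial$. For everything else we use (\ref{slice}). So any $SU(3)$-covariant coefficient built from (\ref{approx}) that vanishes on the smeared solution acts on our spaces with norm
\be\label{E3}
\le C/R+C_Z\eps\,.
\ee

\subsection{Keeping the auxiliary source inside the tubes}

The last equation in (\ref{aux}) has the form $h_0\wedge\cD\alpha=\psi\,\vol$, with $\psi$ supported in the tubes. By symmetry $\psi$ is odd in $y$ and even under the inversion. So $\int\psi\,\d^3y=0$, and the dipole density $D_i(x)=\int y^i\psi\,\d^3y$ has no $k=0$ mode. We claim that there is a linear solution $\alpha=\mathcal B\psi$, supported in the tubes, with
\be\label{E4}
\|\mathcal B\psi\|_2\le C[\psi]\,,\qquad[\psi]\equiv r_0^2\|\psi\|_0+r_0^{-3/2}\big\|e^{\sigma|k|}D\big\|_{H^7(\mathbb T^3)}\,.
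\ee

For closed primitive $u$ and a function $f$ with $\d f=\iota_\xi\omega$, two integrations by parts give
\be\label{lie}
\int f\,u\wedge\cD\alpha=\int\mathcal L_\xi u\wedge\alpha\,.
\ee
Now $\mathcal L_\xi h_0$ is the action on $h_0$ of the Hessian of $f$, seen as an element of $\mathfrak{sp}(6)$, and the kernel of this action is $\mathfrak{su}(3)$. So $h_0\wedge\cD\alpha$ is the double divergence of a symmetric tensor, algebraic in $\alpha$, which can be any tensor orthogonal to $\mathfrak{su}(3)$. In $(x,y)$ blocks these tensors are $z\,\mathbf 1+\left(\begin{smallmatrix}-a&b\\b&a\end{smallmatrix}\right)$, with $a$ and $b$ symmetric matrices. Shift $a\to a-z\mathbf 1$, and absorb $\partial_{x^i}\partial_{x^j}a^{ij}$ into $z$ with the bounded multiplier $k_ik_j/|k|^2$. In units of $r_0$, with $\kappa=r_0k$, we must then solve
\be\label{ball}
\partial_i\partial_ja^{ij}+2i\kappa_i\partial_jb^{ij}-|\kappa|^2z=r_0^2\psi
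\ee
with support in the unit ball of $y$. We first ignore $W$.

Split off the term $-r_0^{-2}D_i\partial_i\zeta$ from the right-hand side. For $|\kappa|>2$ we absorb it in $z$. For $0<|\kappa|\le2$ we absorb it with
\be
b^{ij}=\frac{i\zeta}{2r_0^2|\kappa|^2}\big(\kappa_iD_j+\kappa_jD_i-\delta_{ij}\,\kappa\cdot D\big)\,,
\ee
whose norm is bounded by the second term in $[\psi]$.

The remainder $\psi'$ has no monopole or dipole moment. Bogovskii's operator is a right inverse of the divergence on functions of zero mean in a ball, and it maps $H^j_0$ to $H^{j+1}_0$ for all $j\geq0$ \cite{Bog}. Applying it twice and symmetrising gives $a_0$ with $\partial_i\partial_ja_0^{ij}=\psi'$. For $|\kappa|\le2$ we take $a=a_0$.

For $|\kappa|>2$, let $T$ shrink a function by the factor $1-1/|\kappa|$ and then mollify it on the scale $1/(2|\kappa|)$. This keeps the support in the ball. The operator $T$ is bounded on each $H^j$, gains two derivatives at a cost $C|\kappa|^2$, and obeys $\|(1-T)f\|_{H^j}\le C|\kappa|^{-1}\|f\|_{H^{j+1}}$. We take
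\be
a=(1-T)^2a_0\,,\qquad z=-|\kappa|^{-2}\,\partial_i\partial_j(2T-T^2)a_0^{ij}\,.
\ee
In both cases $\|(a,z)\|_{H^{j+2}}+|\kappa|^2\|(a,z)\|_{H^j}\le C\|\psi'\|_{H^j}$ for $j\le8$. Summing over $k$ and averaging over $\mathcal G$ gives (\ref{E4}) without $W$.

Inside the tubes $\Theta$ does not depend on $r$. Conjugating $h_0\wedge\cD$ by $W$ therefore only produces terms of the second kind in (\ref{conj}). They have no $\ell=1$ part, and so no dipole. Their norm as maps from $|\cdot|_2$ to $r_0^2|\cdot|_0$ is at most $C_Zr_0$. Another Neumann series proves (\ref{E4}).

We will apply $\mathcal B$ to two kinds of terms. For closed primitive $u$,
\be\label{E5}
[u\wedge j_0]\le\frac CR\|u\|_2\,,\qquad[(h_1-h_0+u)\wedge\cD\alpha]\le\Big(\frac CR+C_Z\eps+C_Z\eps^{-3/2}\|u\|_2\Big)\|\alpha\|_2\,.
\ee
For the first term in $[\,\cdot\,]$ these follow from $j_0\sim\eps r_0^{-3}$, (\ref{E1}), (\ref{E2}) and (\ref{E3}). The dipoles need closedness.

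The form $u\wedge j_0$ involves only the component $u_{xxx}$. Write $y^i\zeta_I=\partial_i\hat\zeta$, where $\hat\zeta\sim r_0^{-1}$ is supported in the tube. Integrate by parts and use $\d u=0$ to turn $\partial_yu_{xxx}$ into $\partial_xu_{xxy}$. The dipole then has norm at most $C\eps r_0^{1/2}\|u\|_2$, as required.

For the second bound we take $f=y^if_i(x)$ in (\ref{lie}). This shows that the dipole of $u\wedge\cD\alpha$ is a sum of $y$-integrals of
\be
\alpha\,\partial_xu\,,\qquad\partial_x(\alpha u)\,,\qquad\partial_x(\alpha\,y\partial_yu)\,,\qquad\partial_x^2(y\,\alpha u)\,.
\ee
Each integral gains $r_0^{3/2}$ by Cauchy--Schwarz. Since $|y|\le r_0$, seven more $x$-derivatives lead only to products of the type estimated in (\ref{E2}). The same argument applies to the radial and analytic parts of $h_1-h_0$, which are separately closed and primitive, with (\ref{E3}) in place of (\ref{E2}).

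\subsection{The solution outside the tubes}\label{sec:outside}

Put $h=h_1+u$ and $t=t_1+t'$, with $u$ closed, primitive and of zero mean. Since $h_1\wedge j_0=0$, the system (\ref{aux}) is the fixed point problem
\be\label{fixed}
\begin{aligned}
\alpha&=\mathcal B\big(u\wedge j_0-(h-h_0)\wedge\cD\alpha\big)\,,&\quad u&=-\Delta^{-1}\big(\cD(N_3+\alpha)+4\pi\eps(h-h_0)\big)\,,\\
c&=c-\tfrac17\textstyle\int U\,,& t'&=\Delta^{-1}\big(\Lambda\d N_1-5\mu\,(U-\textstyle\sum_I(S_I-1))\big)\,.
\end{aligned}
\ee
We identify six-forms with functions using $\vol$, and we substitute the first equation into the second. The map acts on symmetric $v=(\alpha,u,c,\d t')$, with the norm $\|\cdot\|_2$.

At $v=0$ the right-hand sides have norm at most $C_Z\eps^2$. Indeed (\ref{diag}) is affine in each $S_I$, so the nonlinear terms contain a product $(S_I-1)(S_J-1)$ with $I\ne J$. As the planes are disjoint, these behave like $\eps^2/(r+r_0)$, and $1/r$ is square integrable in three dimensions. The other errors are of size $\mu t_1$, $(\d t_1)^2$, $(h_1-h_0)\d t_1$ and $\eps(h_1-h_0)$, and none is larger.

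Next consider the derivative of the map on a ball of radius $2C_Z\eps^2$. At $p=0$ we have $S=\tau^6q(h)$ and $\cK\propto\tau^5$. So at the smeared point the linear term of $\int U$ is $7c$, which cancels in (\ref{fixed}). The linear term of $N_3$ is $5(c+2\mu t)\,\mathrm{Im}\,\Omega$, and $\cD$ kills its constant part. All other linear terms, apart from those in (\ref{E5}), carry a factor $\mu$ or $\eps$. The rest is bounded by (\ref{E1}), (\ref{E2}), (\ref{E3}) and (\ref{E4}). The Lipschitz constant is therefore at most
\be
C/R+C_Z\eps^{1/2}\,.
\ee
We fix $R$ such that $C/R<\frac14$ and such that $\sup|h-h_0|$ is small enough for the argument after (\ref{dF2}). For \emph{every} $Z$, the map is then a contraction of the ball once $\eps$ is small. Its fixed point obeys
\be\label{vbound}
\|v\|_2\le C_Z\eps^2\,.
\ee
It lies in $H^{10}(\mathbb T^6)$, so it is a classical solution of (\ref{aux}). It solves (\ref{BPS}) exactly for $r>r_0$.

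\subsection{Continuing into the hole}\label{sec:inside}

We now forget $j_0$, $\alpha$ and the fields in the tubes. For $r>r_0$ the triple $w=(\tau,p,h)$ obeys
\be\label{second}
\Delta\tau=2\mu\,\mathrm{div}\,p\,,\qquad\Delta p=\d\Lambda\d N_1-5\mu\,\d U\,,\qquad\Delta h=-\cD N_3-4\pi\eps h\,.
\ee
There this is a small perturbation of a triangular system with Laplacians on the diagonal. It is elliptic, so $w$ is real analytic \cite{Morrey}.

We use (\ref{second}) as an evolution equation in $\hat r=r/\eps$, from $\hat r=2R$ down to $\hat r=\eta$. In units of $\eps$, the flat-space solution $w_*=(1,0,h_S)$ with $S=1-1/\hat r$ solves it up to terms of order $\mu\eps$.

At $w_*$ the matrix multiplying $\partial_{\hat r}^2w$ is $1+\mathcal N$, where $\mathcal N$ comes from $N_1$ and $N_3$. By rotational symmetry take $\d r=\d y^1$. The image of $\mathcal N$ lies in the subspace with $\delta\tau=0$, $\delta p\propto\d y^1$ and $\delta h=\d y^1\wedge\delta a$. There is no mixing between $p$ and $h$, since $q$ is even in $p$. On this subspace $\mathcal N$ is the difference between the symbols (\ref{symbol}) at $S$ and at $S=1$, which vanishes. So $\mathcal N^2=0$, and the evolution is non-characteristic for every value of $S$, including $S\le0$.

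To cover the whole interval we use the abstract Cauchy--Kovalevskaya theorem \cite{CK}. Let $B_s$, $0<s\le1$, be a decreasing scale of Banach spaces. Suppose that $\mathcal F$ depends continuously on time and that, on balls of radius $\vartheta$ and for $s'<s$,
\be\label{CKhyp}
\|\mathcal F(f)-\mathcal F(g)\|_{B_{s'}}\le\frac{C_1\|f-g\|_{B_s}}{s-s'}\,,\qquad\|\mathcal F(0)\|_{B_s}\le\frac{C_2}{1-s}\,.
\ee
Then $\dot f=\mathcal F(f)$, $f(0)=0$, has a unique solution in the ball of $B_{1/2}$ for a time $c_0\min(1/C_1,\vartheta/C_2)$. Here $c_0$ is an absolute constant, since rescaling $f$ and time reduces to $C_1=C_2=\vartheta=1$.

Write $y=\eps\hat r\,\gamma e_1$ with $\gamma\in SO(3)$, and rotate all form indices by $\gamma^{-1}$. Let $f$ consist of $w-w_*$ and its first derivatives along $\partial_{\hat r}$, the left-invariant vector fields of $SO(3)$, and $\eps\gamma^{-1}\partial_x$. Then (\ref{second}) becomes a first-order system $\partial_{\hat r}f=\mathcal F(f)$, affine in the tangential derivatives of $f$. By rotational covariance, $\gamma$ appears only through $\eps\gamma^{-1}\partial_x$. The coefficients are holomorphic in $\hat r$ and in $f$ near zero, with bounds that depend on $R$ and $\eta$ but not on $Z$ or $\eps$.

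Let $B_s$ be the space of bounded holomorphic functions on
\be
\big\{|\mathrm{Im}\,x|<s\sigma/3\big\}\times\big\{\gamma e^{i\theta}:\ \gamma\in SO(3),\ \theta\in\mathfrak{so}(3),\ |\theta|<sZ/3\big\}\,,
\ee
with norm $e^{sZ}\sup|f|$. By Cauchy's estimate an angular derivative costs $3/(Z(s-s'))$, and $\eps\gamma^{-1}\partial_x$ costs $C_Z\eps/(s-s')$. A term without derivatives costs $e^{-Z(s-s')}\le1/(Z(s-s'))$. Hence
\be
C_1\le C(R,\eta)/Z+C_Z\eps\,.
\ee

At $\hat r=2R$ we have $\Theta\ge\frac12(Z(\ell-5)+\sigma|k|)$. By (\ref{vbound}) and the trace theorem, the blocks of $v$ and $r_0\partial v$ there are at most $C_Z\eps^{1/2}e^{-\Theta}$. Harmonics of spin $\ell$ grow like $e^{\ell|\theta|}$, and the background (\ref{approx}) differs from $w_*$ by $O(\eps)$. So the Cauchy data have norm at most $C_Z\eps^{1/2}$ in $B_1$. After subtracting them from $f$ we have $C_2\le C_Z\eps^{1/2}$, and we take $\vartheta=ZC_Z\eps^{1/2}$.

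We can now choose $Z$, depending only on $R$ and $\eta$, so large that the existence time exceeds $2R$ for all small $\eps$. We obtain a solution on $\eta\le\hat r\le2R$ with
\be\label{near}
w=w_*+O(\eps^{1/2})\,,
\ee
and the same holds for first derivatives in units of $\eps$. By uniqueness it agrees locally with the solutions of the classical Cauchy--Kovalevskaya theorem, so it is also analytic in $\hat r$. It is therefore the analytic continuation of the exterior solution.

Reality, $\mathcal G$-symmetry, the descent from $SO(3)$ to $S^2$, the constraints $\d\tau=2\mu p$ and $\d h=0$, and the equations (\ref{BPS}) are all analytic identities. They hold near $\hat r=2R$, and so they hold throughout. We have thus solved (\ref{BPS}), with no source, on all of $r>\eta\eps$.

The estimate (\ref{main}) follows from (\ref{diag}), (\ref{point}) and (\ref{vbound}) for $r\ge2r_0$, and from (\ref{near}) for smaller $r$. By (\ref{near}), $S$ has exactly one zero on each radial ray. This zero is simple and lies at $\hat r=1+O(\eps^{1/2})$. The region $S>0$ is connected and contains the almost flat bulk, so the metric is positive definite there.

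\subsection{Comments on the singularity and the flux quanta}

It remains to identify the singularity. We claim that for $\eta\eps<r<2r_0$,
\be\label{normal}
(\Phi_+,\rho)=\tau^{-1/2}\,\mathcal O\cdot\big(e^{-i\omega},h_S\big)\,,\qquad\mathcal O=1+O(\eps^{1/2})\in\mathrm{Spin}(6,6)\,,
\ee
where $S$ is the exact warp function and $\mathcal O$ is analytic across $S=0$.

A dilation in $GL(6)$ takes $\tau^{1/2}\Phi_+$ to $e^{-i\omega}$. It takes $\tau^{1/2}\rho$ to a form with quartic invariant $S$, within $O(\eps^{1/2})$ of $h_S$, in the 20-dimensional space of compatible odd forms. The stabiliser $SU(3,3)$ of $e^{-i\omega}$ acts on this space and preserves $q$. By the inverse function theorem it is enough to show that $\mathfrak{su}(3,3)\cdot h_S$ and $\nu_0$ span the space for every $S$.

Sort the primitive three-forms by their number of $\d x$ legs, as $1+6+6+1$, the first being $\nu_0$. The element $E\in\mathfrak{gl}(3)$ produces the symmetric matrix $\mathrm{tr}E-E-E^T$ in the part with two legs. The shear $\delta x=Ey$, with $E$ symmetric, produces $\mathrm{tr}E-E$ in the part with one leg. The shear $\delta y=Ex$ produces $\mathrm{tr}E$ in the part with three legs. These maps are onto. The remaining generators act on the one-form part by contracting $h_S$ with bivectors. This is onto too, because $\iota_\xi h_S\ne0$ for all $\xi\ne0$, even at $S=0$. This proves (\ref{normal}).

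To read off the metric, factor $\mathcal O$ into a $B$-shift, a frame change $E$ and a bivector transformation $\beta$. Then
\be
g_6=E^T\big(g_S^{-1}-\beta g_S\beta\big)^{-1}E\,,\qquad E-1,\ \beta=O(\eps^{1/2})\,.
\ee
In the frame $E$ this is the O6 metric with a relative error $O(\eps/S)$, and (\ref{SK}) then gives $e^\phi\simeq S^{-3/4}$. In the last layer $S\lesssim\eps$ the bivector can matter. There we only claim the covariant statement (\ref{normal}), and not that the ordinary metric keeps the O6 exponents. The layer has a coordinate thickness of at most order $g_s/n$ in string units.

Finally we check the flux quanta. Extend $H$ over the tubes as in section~\ref{sec:outside}. Its class is the smeared one, and (\ref{dF2}) shows that the Page charge of each plane is exactly $-4$ in string units. The four-form quanta are the periods of $F_4-F_2^2/2F_0$, which is closed and invariant under $B$-transforms. Its periods on the cycles $S^2\times\mathbb T^2$ around a plane vanish by the reflection symmetry. So its class extends to $\mathbb T^6$, where $\mathcal G$-invariance makes it equal to $n\,\omega^2/2$ for a single number $n$. Evaluating on the torus $x^1=y^1=\frac14$, which avoids all planes, gives
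\be
n=\frac{6}{\pi M\eps}\big(1+O(\eps)\big)\,.
\ee
All our estimates are uniform when $r_0/\eps$ ranges over $[R,2R]$. At fixed $r_0$ the fixed point of (\ref{fixed}) depends continuously on $\eps$, so $n$ sweeps out an interval whose endpoints have a ratio close to $2$. These intervals cover all large $n$, and in particular all large quantised values. The relations (\ref{scaling}) hold up to relative corrections of order $1/n$. This completes the proof.

\section{Conclusion}

We have shown that a smeared DGKT vacuum is the large-flux limit of exact supersymmetric solutions of massive IIA supergravity with fully localised O6 planes. These solutions have no source anywhere in spacetime. At a fixed distance from the planes, in units of $L$, they differ from the smeared solution by $O(1/n)$. At distances of order $g_s$ they converge to the O6 plane in flat space. The hierarchy $L_{\rm AdS}/L\sim n^{1/2}$ is unchanged. This extends the conclusion of \cite{BVR} from parallel planes in a no-scale Minkowski vacuum to the scale-separated AdS vacua that motivated it.

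The result has limits. We used a flat Calabi--Yau with disjoint planes and equal four-form fluxes, and we say nothing about intersecting planes. We have not estimated how large $n$ must be. We also do not claim uniqueness. The continuation stops at $r=\eta\eps$, and different auxiliary sources can leave different small multipole moments inside the hole. Two-derivative supergravity is not expected to fix these, since it is unreliable that close to an O6 plane. Fixing them requires a string-theoretic description of the O6 plane with Romans mass, so the worries of \cite{Banks} on that point remain. In this example, however, the nonlinear 10D equations are no obstruction to localisation.

\end{document}
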